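\documentclass{elsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dagw}{dagw}
\DeclareMathOperator{\kw}{kw}

\begin{document}
\begin{frontmatter}
  \title{Recontamination versus DAG-width: a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

  \begin{abstract}
    The DAG-width of a digraph is the number of cops needed to catch a
    visible robber without ever letting him regain ground. Kreutzer
    and Ordyniak showed that fewer cops may suffice when this
    restriction is dropped, which raises the question whether the two
    numbers are within a constant factor. We prove that they are: if
    $k$ cops catch the robber, then $40k$ cops catch him
    monotonically. The proof carries the pushing argument of Lyaudet,
    Mazoit and Thomass\'e over to a cut function which is not
    symmetric. It also gives a dual object for DAG-width, and bounds
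    DAG-width linearly in Kelly-width.
  \end{abstract}
\end{frontmatter}

\section{Introduction}

Many width parameters can be described by a game in which cops chase a
robber. Decompositions correspond to \emph{monotone} strategies, those
in which the territory of the robber never grows. For tree-width,
Seymour and Thomas~\cite{SeTh93} proved that monotonicity costs no
extra cop. For directed path-width it costs at most one~\cite{Ba06},
and for directed tree-width, where the robber must stay in a strong
component, it costs at most a constant factor~\cite{JoRoSeTh01}.

We consider the game in which a visible robber may run along any
directed path free of cops. Let $\cn(G)$ be the number of cops needed
to catch him in a digraph $G$. Berwanger et al.~\cite{BeDaHuKrOb12}
proved that the number of cops needed to do so monotonically is the
\emph{DAG-width} $\dagw(G)$. These numbers differ: for every $p\geq2$,
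Kreutzer and Ordyniak~\cite{KrOr08} give a digraph with $\cn(G)=3p-1$
and $\dagw(G)=4p-2$. Kaiser, Kreutzer, Rabinovich and
Siebertz~\cite{KaKrRaSi14} list among the main open problems of graph
searching the question whether the cost of monotonicity in this game
is bounded by a constant factor, or even by some function.

The closest published result is in~\cite{KaKrRaSi14,AmKaKrRaSi15}. If
$k$ cops win with a strategy of a restricted kind, called \emph{weakly
monotone}, then $O(k^2)$ cops win monotonically. It follows that
DAG-width is at most quadratic in the \emph{Kelly-width} $\kw(G)$.
Hunter and Kreutzer~\cite{HuKr08}, who introduced Kelly-width,
conjectured that the two widths are within constant factors of each
other.

In this paper we settle the monotonicity question by proving that
every digraph $G$ satisfies
\[
  \cn(G)\leq\dagw(G)\leq 40\cn(G).
\]
We also obtain $\dagw(G)\leq80\kw(G)$, which is one of the two
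inequalities conjectured by Hunter and Kreutzer.

Our starting point is the proof by Lyaudet, Mazoit and
Thomass\'e~\cite{LyMaTh09} of the duality theorem of Amini et
al.~\cite{AmMaNiTh09}. They remove the overlap between two partial
decompositions by \emph{pushing} a part, that is, by enlarging it at no
cost, and they find the dual object in the complement of a family of
small sets. For branch-width, the part is pushed onto a minimum cut,
an uncrossing argument which goes back to~\cite{RoSe91}.
Erde~\cite{Er17} used related ideas for directed path-width.

In a digraph, the number of out-neighbours of a set is submodular but
not symmetric. We can still push a set, but we cannot subtract it from
the other sets, so the overlap stays. The cops who guard one set then
stand inside another one, from which they cannot be lifted, and such
cops may pile up during the play. Our remedy is to push further than a
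minimum cut. We push until the cops left inside each relevant set are
at most four times as many as its out-neighbours. This may increase
the size of the cut, and a potential function shows that the total
increase is bounded.

Section~\ref{sec:tangles} defines the game and our dual object, the
out-tangle. In Section~\ref{sec:pieces}, we show by pushing that a
digraph without an out-tangle has a family of sets, its pieces, which
is closed under intersection. In Section~\ref{sec:chains}, we arrange
pieces in chains along which cops do not pile up. In
Section~\ref{sec:clearable}, we turn these chains into a monotone
strategy and derive the two bounds.

\section{Out-tangles}
\label{sec:tangles}

Throughout, $G$ is a finite digraph with nonempty vertex set $V$, and
$k$ is a positive integer. For $X\subseteq V$, the \emph{border}
$\partial X$ is the set of vertices outside $X$ which have an
in-neighbour in $X$. The \emph{order} of $X$ is $|\partial X|$, and we
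write $N[X]=X\cup\partial X$. We have $N[X\cup X']=N[X]\cup N[X']$ and
$N[X\cap X']\subseteq N[X]\cap N[X']$. Since $|\partial X\cap
W|=|N[X]\cap W|-|X\cap W|$, it follows that for every $W\subseteq V$,
\begin{equation}\label{eq:sub}
  |\partial(X\cup X')\cap W|+|\partial(X\cap X')\cap W|
  \leq|\partial X\cap W|+|\partial X'\cap W|.
\end{equation}
In particular, the order is submodular. We also often use that
$\partial(X\cup X')\subseteq\partial X\cup\partial X'$. For
$S\subseteq V$ and $r\notin S$, we denote by $R_S(r)$ the set of
vertices reachable from $r$ in $G-S$.

A position of the game with $k$ cops consists of a set $S$ of at most
$k$ vertices, occupied by the cops, and a vertex $r\notin S$, occupied
by the robber. Initially $S$ is empty and the robber chooses $r$. In
each round the cops announce their next set $S'$, and the robber moves
to a vertex of $R_{S\cap S'}(r)\setminus S'$. He is caught if there is
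none. A strategy of the cops is \emph{monotone} if the set $R_S(r)$
never gains a vertex during a play. The only result that we need about
DAG-width is that $\dagw(G)\leq k$ if and only if $k$ cops have a
monotone winning strategy~\cite[Lemma~15 and
Theorem~16]{BeDaHuKrOb12}.

An \emph{out-tangle of order $k$} is a family $\mathcal{T}$ of subsets
of $V$ which is closed under taking supersets, contains $V$ but not
$\emptyset$, and satisfies the following for every $X\in\mathcal{T}$
of order at most $k$:
\begin{itemize}
\item $X\setminus\{v\}\in\mathcal{T}$ for every $v\in X$;
\item if $X=X_1\cup X_2$, then $X_1\in\mathcal{T}$ or
  $X_2\in\mathcal{T}$.
\end{itemize}

\begin{lem}\label{lem:escape}
  Let $\mathcal{T}$ be an out-tangle of order $k$. If
  $X\in\mathcal{T}$, $\partial X\subseteq S$ and $|S|\leq k$, then
  $R_S(r)\in\mathcal{T}$ for some $r\in X\setminus S$. Consequently,
  $\cn(G)>k$.
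\end{lem}
\begin{pf}
  Delete the vertices of $S$ from $X$ one at a time. The border stays
  inside $S$, so $X\setminus S\in\mathcal{T}$. This set is nonempty,
  and it is the union of the sets $R_S(r)$ with $r\in X\setminus S$.
  Any union of some of these sets has its border in $S$, so one of
  them belongs to $\mathcal{T}$.

  The robber can therefore keep $R_S(r)$ in $\mathcal{T}$ forever. He
  applies the first statement to $V$ and $\emptyset$ at the start, and
  to $R_{S\cap S'}(r)$ and $S'$ in each round.
  \hfill\strut\qed
\end{pf}

\section{Pushed sets and systems of pieces}
\label{sec:pieces}

Let $T\subseteq M\subseteq V$. We say that $T$ is \emph{pushed in $M$}
if $|\partial X|>|\partial T|$ whenever $T\subsetneq X\subseteq M$. In
particular, $M$ is pushed in itself. This is essentially the
extremality condition of Marx's important separators~\cite{Ma06}, and
the next two lemmas are standard uncrossing arguments.

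\begin{lem}\label{lem:pushed}
  Let $T$ be pushed in $M$.
  \begin{itemize}
  \item[(i)] If $X\subseteq M$, then $|\partial(X\cap T)|\leq|\partial
    X|$, and the inequality is strict if $X\not\subseteq T$.
  \item[(ii)] If $M'\subseteq M$, then $T\cap M'$ is pushed in $M'$.
  \item[(iii)] Every set which is pushed in $T$ is pushed in $M$.
  \end{itemize}
\end{lem}
\begin{pf}
  We have $|\partial(X\cup T)|\geq|\partial T|$, strictly if
  $X\not\subseteq T$, so (i) follows from submodularity. If $T\cap
  M'\subsetneq X\subseteq M'$, then $X\not\subseteq T$ and $X\cap
  T=T\cap M'$, so (ii) follows from (i). Finally, let $T'$ be pushed
  in $T$ and let $T'\subsetneq X\subseteq M$. Then $|\partial
  X|\geq|\partial(X\cap T)|\geq|\partial T'|$. The first inequality is
  strict if $X\not\subseteq T$, and the second one is strict
  otherwise.
  \hfill\strut\qed
\end{pf}

\begin{lem}\label{lem:push}
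  For every $U\subseteq M$, there is a set $T\supseteq U$, pushed in
  $M$, such that $|\partial(X\cup T)|\leq|\partial X|$ whenever
  $U\subseteq X\subseteq V$. In particular, $|\partial T|\leq|\partial
  U|$.
\end{lem}
\begin{pf}
  Among the sets of minimum order between $U$ and $M$, let $T$ be
  inclusion-wise maximal. Then $T$ is pushed in $M$. If $U\subseteq
  X$, then $|\partial(X\cap T)|\geq|\partial T|$, and submodularity
  gives the inequality.
  \hfill\strut\qed
\end{pf}

An \emph{assembly} of a set $Y$ from a family $\mathcal{F}$ is a
sequence $\emptyset=D_0\subseteq\dots\subseteq D_s=Y$ of sets of order
at most $k$ such that, for each $i\geq1$, either $|D_i\setminus
D_{i-1}|\leq1$ or $D_i=D_{i-1}\cup T$ for some $T\in\mathcal{F}$. A
\emph{$k$-system} is a family of sets of order at most $k$, called
\emph{pieces}, with the following properties.
\begin{itemize}
\item[(P1)] The sets $\emptyset$ and $V$ are pieces, and so is the
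  intersection of any two pieces.
\item[(P2)] If $Y$ is a piece and $U\subseteq Y$, there is a piece $T$
  with $U\subseteq T\subseteq Y$ and $|\partial T|\leq|\partial U|$.
\item[(P3)] Every piece $Y$ has an assembly from the pieces strictly
  contained in $Y$.
\end{itemize}

\begin{thm}\label{th:system}
  If $G$ has no out-tangle of order $k$, then $G$ has a $k$-system.
\end{thm}
\begin{pf}
  Given a sequence $M_0=\emptyset,M_1,\dots,M_r$ of distinct sets, let
  $\mathcal{F}_n$ be the family of sets which are pushed in some $M_i$
  with $i\leq n$. Choose a longest sequence such that, for $1\leq
  n\leq r$,
  \begin{itemize}
  \item $M_n\cap M_i$ is pushed in $M_i$ for every $i<n$;
  \item $M_n$ has an assembly from $\mathcal{F}_{n-1}$.
  \end{itemize}
  We prove that $\mathcal{F}_r$ is a $k$-system. Its members have
  order at most $k$, since the sets $M_n$ do.

  Call a set \emph{small} if it is contained in some $M_n$. We claim
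  that a set $X$ of order at most $k$ is small if $X=X_1\cup X_2$ or
  $X=X_1\cup\{v\}$, with $X_1$ and $X_2$ small. Apply
  Lemma~\ref{lem:push} to each $X_j$, in some $M_n$ which contains it,
  to get $T_j\in\mathcal{F}_r$. In the first case, set $D=T_1\cup
  T_2=X\cup T_1\cup T_2$. In the second case, set
  $D=T_1\cup\{v\}=X\cup T_1$. By Lemma~\ref{lem:push}, $D$ has order
  at most $k$, so $\emptyset,T_1,D$ is an assembly from
  $\mathcal{F}_r$.

  As long as some $D\cap M_i$ is not pushed in $M_i$, apply
  Lemma~\ref{lem:push} to $D\cap M_i\subseteq M_i$ and add the
  resulting set to $D$. This strictly enlarges $D$ without increasing
  its order, so it extends the assembly. The final set $D$ satisfies
  both conditions required of $M_{r+1}$. Our sequence is longest, so
  $D$ already appears in it. Hence $X$ is small, as claimed.

  If $V$ were not small, the sets which are not small would form an
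  out-tangle of order $k$ by the claim. So $V$ is one of the $M_n$,
  and both $\emptyset$ and $V$ belong to $\mathcal{F}_r$.

  Let $Y$ be pushed in $M_n$ and $T$ be pushed in $M_i$, with $i\leq
  n$. We use Lemma~\ref{lem:pushed}(ii) and (iii) twice. The set
  $Y\cap M_i$ is pushed in $M_n\cap M_i$, and thus in $M_i$. Hence
  $Y\cap T$ is pushed in $T$, and thus in $M_i$. This proves (P1).
  Property (P2) follows from Lemmas~\ref{lem:push}
  and~\ref{lem:pushed}(iii).

  For (P3), let $Y\in\mathcal{F}_r$ be nonempty, and take the least
  $n$ such that $Y$ is pushed in $M_n$. Take an assembly of $M_n$ from
  $\mathcal{F}_{n-1}$ and intersect all its terms with $Y$. By
  Lemma~\ref{lem:pushed}(i), the orders remain at most $k$. Each step
  now adds at most one vertex, or a set $Y\cap T$ with
  $T\in\mathcal{F}_{n-1}$. We have just seen that $Y\cap
  T\in\mathcal{F}_{n-1}$, so $Y\cap T\neq Y$ by the choice of $n$.
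  \hfill\strut\qed
\end{pf}

\section{Chains}
\label{sec:chains}

We now fix a $k$-system. In what follows, $H$ should be thought of as
a set of vertices on which cops have been left behind.

A piece $T$ is \emph{light} for $H$ if $|H\cap T|\leq4|\partial T|$,
and \emph{heavy} otherwise. A piece $Y$ \emph{tolerates} $H$ if
$|H\cap Y|\leq9k$ and every piece strictly contained in $Y$ is light
for $H$. This only depends on $H\cap Y$. It remains true when $H$ is
replaced by a subset, or $Y$ by a piece contained in $Y$.

Placing cops on the border of a set $A$ may make some pieces heavy. We
then push $A$ by adding a minimal heavy piece to it. To control the
order of $A$, we set
\[
  g_A(U)=|H\cap U|+3|\partial A\setminus U|-4|\partial U\cap N[A]|
  \quad\mbox{and}\quad
  \Phi(A)=\max_{U\subseteq V}g_A(U).
\]
Taking $U=\emptyset$ for the lower bound, we have
\begin{equation}\label{eq:phi}
  3|\partial A|\leq\Phi(A)\leq|H|+3|\partial A|.
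\end{equation}

\begin{lem}\label{lem:potential}
  If $T$ is an inclusion-wise minimal piece which is heavy for
  $H\cup\partial A$, then $\Phi(A\cup T)\leq\Phi(A)$.
\end{lem}
\begin{pf}
  Fix $U\subseteq V$. We show that $g_{A\cup T}(U)$ is at most
  $g_A(U)$ or at most $g_A(T\cup U)$. Set $W=N[A\cup T]$ and
  \[
    a=|(\partial A\cap T)\setminus U|,\quad
    d=|\partial T\setminus(N[A]\cup U)|,\quad
    e=|(H\cap T)\setminus U|.
  \]

  Let $\psi(X)=4|\partial X|-|(H\cup\partial A)\cap X|$. By (P2), some
  piece $T'$ between $T\cap U$ and $T$ satisfies
  $\psi(T')\leq\psi(T\cap U)$. Either $T'=T$, or
  $\psi(T')\geq0>\psi(T)$. In both cases $\psi(T)\leq\psi(T\cap U)$,
  and so
  \begin{equation}\label{eq:min}
    4|\partial T|-4|\partial(T\cap U)|\leq e+a.
  \end{equation}
  The vertices counted by $d$ lie in $\partial(T\cup U)\cap W$ but not
  in $N[A]$. Since $W$ contains $\partial T$ and $\partial(T\cap U)$,
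  inequality~\eqref{eq:sub} gives
  \begin{equation}\label{eq:uncross}
    d+|\partial(T\cup U)\cap N[A]|
    \leq|\partial U\cap W|+|\partial T|-|\partial(T\cap U)|.
  \end{equation}

  Let $s=|H\cap U|+3|\partial A\setminus(T\cup U)|-4|\partial U\cap
  W|$. The border of $A\cup T$ is the disjoint union of $\partial
  A\setminus T$ and $\partial T\setminus N[A]$, so $g_{A\cup
    T}(U)=s+3d$. Since $N[A]\subseteq W$, we have $g_A(U)\geq s+3a$.
  By~\eqref{eq:min} and~\eqref{eq:uncross}, we have $g_A(T\cup U)\geq
  s+4d-a$. The first bound suffices when $d\leq a$, and the second one
  when $d\geq a$.
  \hfill\strut\qed
\end{pf}

Let $Y$ be a piece which tolerates $H$, and let
$\emptyset=A_0\subseteq A_1\subseteq\dots\subseteq A_n$, with
$n\geq1$, be subsets of $V$. They need not be contained in $Y$. Step
$i$ of this sequence is \emph{short} if $|Y\cap(A_i\setminus
A_{i-1})|\leq1$, and \emph{long} otherwise. The sequence is a
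\emph{$(Y,H)$-chain} if
\begin{itemize}
\item[(C1)] $|(Y\cap\partial A_i)\setminus H|\leq5k$ for every $i$;
\item[(C2)] every long step $i$ comes with a piece $Z_i\subsetneq Y$
  which tolerates $H\cup\partial A_{i-1}$ and satisfies $Y\cap
  A_i=(Y\cap A_{i-1})\cup Z_i$.
\end{itemize}
Note that $Z_i\subseteq A_i$, and that $A_0,\dots,A_i$ is again a
$(Y,H)$-chain for $1\leq i\leq n$.

\begin{lem}\label{lem:chain}
  Let $Y$ be a piece which tolerates $H$, and let $Z$ be a piece with
  $Y\not\subseteq Z$. There is a $(Y,H)$-chain $A_0,\dots,A_n$ with
  $A_1=Z$ and $A_n=Y\cup Z$, all of whose terms have order at most
  $5k$.
\end{lem}
\begin{pf}
  We may assume that $H\subseteq Y$, so that $|H|\leq9k$. Let
  $D_0,\dots,D_s$ be the assembly of $Y$ given by (P3). We start with
  the sequence $\emptyset,Z\cup D_0,\dots,Z\cup D_s$, whose terms have
  order at most $2k$. Its first step satisfies (C2) with the piece
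  $Y\cap Z$. Any other step is short, or comes from a step
  $D_i=D_{i-1}\cup M$ where $M\subsetneq Y$ is a piece. We subdivide
  each step of the latter kind as follows.

  Start with $A=Z\cup D_{i-1}$. By~\eqref{eq:phi}, $\Phi(A)\leq15k$.
  As long as some piece contained in $M$ is heavy for $H\cup\partial
  A$, take a minimal such piece $T$ and go from $A$ to $A\cup T$. By
  Lemma~\ref{lem:potential} and~\eqref{eq:phi}, the order of $A$ stays
  at most $5k$. Since $T$ is light for $H$, it meets $\partial A$, so
  $A$ grows and the process stops. We then take $T=M$ and go from $A$
  to $A\cup T=Z\cup D_i$.

  In each of these steps, the pieces strictly contained in $T$ are
  light for $H\cup\partial A$. Moreover $T\subsetneq Y$ is light for
  $H$, so $|(H\cup\partial A)\cap T|\leq4k+5k$. Thus $T$ tolerates
  $H\cup\partial A$.
  \hfill\strut\qed
\end{pf}

When the robber enters the last piece of a chain, we continue with a
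chain inside that piece.

\begin{lem}\label{lem:concat}
  Let $A_0,\dots,A_n$ be a $(Y,H)$-chain whose last step is long. Let
  $Z=Z_n$ and $H'=H\cup\partial A_{n-1}$, and let $P_0,\dots,P_m$ be a
  $(Z,H')$-chain. Then
  \[
    A_0,\dots,A_{n-1},\ A_{n-1}\cup P_1,\dots,A_{n-1}\cup P_m
  \]
  is a $(Z,H')$-chain.
\end{lem}
\begin{pf}
  Condition (C1) holds because $Z\subseteq Y$, $H\subseteq H'$ and
  \begin{equation}\label{eq:concat}
    \partial(A_{n-1}\cup P_t)\subseteq H'\cup\partial P_t
    \quad\mbox{for every }t.
  \end{equation}
  A long step $i\leq n-1$ of the new sequence is also long in the
  $(Y,H)$-chain, and we give it the piece $Z\cap Z_i$. Since
  $Z_i\subseteq A_{n-1}$ and $Z\not\subseteq A_{n-1}$, this piece is
  strictly contained in $Z$. It misses $\partial A_{n-1}$, so it
  tolerates $H'\cup\partial A_{i-1}$. Any later long step comes from a
  long step of $P_0,\dots,P_m$, and by~\eqref{eq:concat} it can keep
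  the same piece.
  \hfill\strut\qed
\end{pf}

\section{Clearable sets}
\label{sec:clearable}

The \emph{clearable} sets form the least family of subsets of $V$
which contains $\emptyset$ and is closed under the two following
rules.
\begin{itemize}
\item (Occupation) If $Q'\subseteq Q$, $Q'$ is clearable and
  $|N[Q]\setminus Q'|\leq40k$, then $Q$ is clearable.
\item (Splitting) If $Q=Q_1\cup Q_2$ has order at most $40k$, and
  $Q_1$, $Q_2$ are clearable sets whose borders miss $Q$, then $Q$ is
  clearable.
\end{itemize}
When the occupation rule applies to $Q'$ and $Q$, it also shows that
every set between $Q'$ and $Q$ is clearable.

\begin{lem}\label{lem:strategy}
  If $V$ is clearable, then $\dagw(G)\leq40k$.
\end{lem}
\begin{pf}
  We show by induction on the rules that, if $Q$ is clearable, $40k$
  cops win monotonically from any position where they occupy $\partial
  Q$ and the robber is in $Q$. For the occupation rule, they stay on
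  $\partial Q$ and also occupy $Q\setminus Q'$. If the robber is not
  caught, he is in $Q'$, and $\partial Q'$ is occupied. The cops
  outside $\partial Q'$ are then lifted. For the splitting rule, the
  robber is in some $Q_j$, and $\partial Q_j\subseteq\partial Q$. The
  cops outside $\partial Q_j$ are lifted. The lifted cops stand
  outside $N[Q']$ in the first case and outside $N[Q_j]$ in the
  second, so the robber gains no vertex.
  \hfill\strut\qed
\end{pf}

To clear a chain, the cops walk down it until the robber stays in the
piece $Z$ of the current step. They would then like to occupy
$\partial Z$. But the robber could answer by running to an earlier
piece, in which these new cops would be left behind. So they approach
$\partial Z$ gradually, along a second sequence of sets built with
Lemma~\ref{lem:chain}. Statement (b) below describes the position
reached when the robber interrupts this approach.

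\begin{thm}\label{th:clear}
  Let $A_0,\dots,A_n$ be a $(Y,H)$-chain, and let $H'=H\cup\partial
  A_{n-1}$.
  \begin{itemize}
  \item[(a)] Every set between $(Y\cap A_n)\setminus H'$ and $Y\cap
    A_n$ is clearable.
  \item[(b)] If step $n$ is long and $P_0,\dots,P_m$ is a
    $(Z_n,H')$-chain, then the following set is clearable:
    \[
      \bigl((Y\cap A_{n-1})\cup(Z_n\cap P_m)\bigr)\setminus
      \bigl(H'\cup\partial(A_{n-1}\cup P_{m-1})\bigr).
    \]
  \end{itemize}
\end{thm}
\begin{pf}
  We prove both statements, for all $H$ and all chains, by
  lexicographic induction on $(|Y|,n)$. We begin with (b), and write
  $Z=Z_n$. Let $C_0,\dots,C_q$ be the $(Z,H')$-chain of
  Lemma~\ref{lem:concat}. Thus $q=n-1+m$, and $C_i=A_i$ for $i\leq
  n-1$.

  The second sequence is obtained by inserting sets in $Z\cup
  A_0,\dots,Z\cup A_{n-1}$. For each long step $i\leq n-1$ of the
  $(Y,H)$-chain with $Z_i\not\subseteq Z$, Lemma~\ref{lem:chain} gives
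  a $(Z_i,H\cup\partial A_{i-1})$-chain $P^i_0,\dots,P^i_{m_i}$ with
  $P^i_1=Z$ and $P^i_{m_i}=Z\cup Z_i$, whose terms have order at most
  $5k$. Between $Z\cup A_{i-1}=A_{i-1}\cup P^i_1$ and $Z\cup A_i$, we
  insert the terms $A_{i-1}\cup P^i_t$ for $2\leq t\leq m_i$. We keep
  repetitions, and denote the result by
  \[
    Z=B_0\subseteq B_1\subseteq\dots\subseteq B_p=Z\cup A_{n-1}.
  \]
  The term $Z\cup A_i$ and the terms inserted just before it have
  \emph{level} $i$. For $b\geq1$, there are two possibilities for a
  term $B_b$ of level $i$.
  \begin{itemize}
  \item If $B_b$ is inserted, then $B_b=A_{i-1}\cup P^i_t$ and
    $B_{b-1}=A_{i-1}\cup P^i_{t-1}$ for some $t\geq2$. Hence
    $B_b\setminus B_{b-1}\subseteq Z_i\subseteq A_i$. By (C1), the set
    $\partial B_b\cup\partial B_{b-1}$ has at most $15k$ vertices in
    $Y\setminus H$.
  \item Otherwise $B_b=Z\cup A_i$, and $B_{b-1}$ is $Z\cup A_{i-1}$ or
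    $Z\cup A_{i-1}\cup Z_i$. Either step $i$ is short or $Z_i\subseteq
    B_{b-1}$, so $B_b\setminus B_{b-1}$ has at most one vertex in $Y$.
    The set $\partial B_b\cup\partial B_{b-1}$ has at most $12k$
    vertices in $Y\setminus H$.
  \end{itemize}

  Set $B_{-1}=\emptyset$. For $0\leq b\leq p$ and $1\leq\ell\leq q$,
  define
  \[
    W(b,\ell)=Y\cap B_b\cap C_\ell,\qquad
    Q(b,\ell)=W(b,\ell)\setminus
    (H'\cup\partial B_{b-1}\cup\partial C_{\ell-1}).
  \]
  We claim that
  \begin{equation}\label{eq:count}
    |N[W(b,\ell)]\setminus Q(b,\ell)|\leq
    \begin{cases}
      40k&\text{if $B_b$ is inserted,}\\
      37k&\text{otherwise.}
    \end{cases}
  \end{equation}
  Indeed, the vertices of this set outside $Y$ lie in $\partial Y$, so
  there are at most $k$ of them. At most $9k+5k$ lie in $Y\cap H'$. At
  most $15k$ others lie in $\partial B_b\cup\partial B_{b-1}$, and at
  most $12k$ if $B_b$ is not inserted, including when $b=0$. Each
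  remaining vertex lies in $(Y\cap B_b\cap\partial C_j)\setminus H'$
  for $j=\ell-1$ or $j=\ell$. If $j\leq n-1$, this last set has at
  most $5k$ vertices by (C1) for the $(Y,H)$-chain. If $j\geq n$, it
  misses $A_{n-1}$ and is thus contained in $Z$, so it has at most
  $5k$ vertices by (C1) for $C_0,\dots,C_q$. This
  proves~\eqref{eq:count}. In particular, if $Q(b,\ell)$ is clearable,
  then so is every set between $Q(b,\ell)$ and $W(b,\ell)$.

  We now show, by induction on $b+\ell$, that $Q=Q(b,\ell)$ is
  clearable whenever $\ell$ is at least the level $i$ of $B_b$. If
  $b=0$, then $Q=(Z\cap C_\ell)\setminus(H'\cup\partial C_{\ell-1})$.
  Since $|Z|<|Y|$, this set is clearable by (a) for the $(Z,H')$-chain
  $C_0,\dots,C_\ell$. So assume that $b\geq1$, and hence $i\geq1$. The
  set $Q_1=Q\cap B_{b-1}$ lies between $Q(b-1,\ell)$ and
  $W(b-1,\ell)$, so it is clearable. There are three cases.
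  \begin{itemize}
  \item The term $B_b$ is not inserted. Then $|Q\setminus Q_1|\leq1$,
    so $|N[Q]\setminus Q_1|\leq37k+1$ by~\eqref{eq:count}, and the
    occupation rule applies.
  \item The term $B_b$ is inserted and $\ell>i$. The set $Q_2=Q\cap
    C_{\ell-1}$ lies between $Q(b,\ell-1)$ and $W(b,\ell-1)$, so it is
    clearable. Since $B_b\setminus B_{b-1}\subseteq A_i\subseteq
    C_{\ell-1}$, we have $Q=Q_1\cup Q_2$. The set $Q$ misses $\partial
    B_{b-1}$ and $\partial C_{\ell-1}$, and therefore misses $\partial
    Q_1$ and $\partial Q_2$. It has order at most $40k$
    by~\eqref{eq:count}, so the splitting rule applies.
  \item The term $B_b=A_{i-1}\cup P^i_t$ is inserted and $\ell=i$.
    Then $C_\ell=A_i$, and (C2) gives $W(b,\ell)=(Y\cap
    A_{i-1})\cup(Z_i\cap P^i_t)$. This set is contained in $A_{n-1}$,
    so it misses $\partial A_{n-1}$. Hence
    \[
      Q=\bigl((Y\cap A_{i-1})\cup(Z_i\cap P^i_t)\bigr)\setminus
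      \bigl(H\cup\partial A_{i-1}\cup
      \partial(A_{i-1}\cup P^i_{t-1})\bigr).
    \]
    Since $i<n$, this set is clearable by (b) for the chains
    $A_0,\dots,A_i$ and $P^i_0,\dots,P^i_t$.
  \end{itemize}
  The level of $B_p$ is $n-1<q$, so $Q(p,q)$ is clearable. The set in
  (b) equals $W(p,q)\setminus(H'\cup\partial C_{q-1})$, which lies
  between $Q(p,q)$ and $W(p,q)$. This proves (b).

  For (a), it is enough to find a clearable set $Q'\subseteq(Y\cap
  A_n)\setminus H'$ such that $X=N[Y\cap A_n]\setminus Q'$ has at most
  $40k$ vertices. Note that $X_0=\partial Y\cup(Y\cap(H'\cup\partial
  A_n))$ has at most $20k$ vertices.
  \begin{itemize}
  \item If step $n$ is short, take $Q'=(Y\cap A_{n-1})\setminus H$.
    This set is empty if $n=1$, and clearable by (a) for
    $A_0,\dots,A_{n-1}$ otherwise. We have $|X\setminus X_0|\leq1$.
  \item If step $n$ is long, apply Lemma~\ref{lem:chain} to the pieces
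    $Z_n$ and $\emptyset$. We get a $(Z_n,H')$-chain $P_0,\dots,P_m$
    with $P_m=Z_n$, whose terms have order at most $5k$. By (b), the
    set $Q'=(Y\cap A_n)\setminus(H'\cup\partial(A_{n-1}\cup P_{m-1}))$
    is clearable. We have $X\setminus X_0\subseteq\partial P_{m-1}$,
    so $|X|\leq25k$.
    \hfill\strut\qed
  \end{itemize}
\end{pf}

We can now prove our main result.

\begin{thm}\label{th:main}
  If $G$ has an out-tangle of order $k$, then $\cn(G)>k$. If it has
  none, then $\dagw(G)\leq40k$. In particular, $\dagw(G)\leq40\cn(G)$.
\end{thm}
\begin{pf}
  The first statement is Lemma~\ref{lem:escape}. If there is no
  out-tangle of order $k$, Theorem~\ref{th:system} gives a $k$-system.
  The piece $V$ tolerates $\emptyset$, so Lemma~\ref{lem:chain} gives
  a $(V,\emptyset)$-chain ending with $V$. By
  Theorem~\ref{th:clear}(a), $V$ is clearable, and
  Lemma~\ref{lem:strategy} applies. For the last statement, take
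  $k=\cn(G)$.
  \hfill\strut\qed
\end{pf}

Kelly-width corresponds to another game, in which the robber is
invisible and \emph{inert}. The cops follow a sequence
$\emptyset=S_0,S_1,\dots$ fixed in advance and known to the robber. He
moves as before, but only in the rounds in which a cop is about to
land on his vertex. Hunter and Kreutzer~\cite{HuKr08} proved that
$\kw(G)$ cops win this game, even monotonically. They also translated
monotone strategies of this game into strategies against a visible
robber. The next argument is a dual form of this translation, which
needs no monotonicity.

\begin{thm}\label{th:kelly}
  If $k$ cops catch an invisible inert robber in $G$, then
  $\dagw(G)\leq80k$. In particular, $\dagw(G)\leq80\kw(G)$.
\end{thm}
\begin{pf}
  By Theorem~\ref{th:main}, it is enough to show that an out-tangle
  $\mathcal{T}$ of order $2k$ lets the inert robber escape $k$ cops.
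  Suppose that in round $i$ he may move to any vertex of some set
  $R=R_{S_i}(r)\in\mathcal{T}$. By Lemma~\ref{lem:escape}, this holds
  for $i=0$, when he chooses his first vertex. Take such a set $R$
  inclusion-wise minimal, and let $K$ be the strong component of
  $G-S_i$ containing $r$. If no later $S_j$ meets $K$, he is safe on
  $r$. Otherwise, let $j>i$ be least such that $S_j$ meets $K$. He
  goes to a vertex $x\in S_j\cap K$ and waits until round $j$.

  The set $S=S_{j-1}\cap S_j$ misses $K$. By Lemma~\ref{lem:escape},
  $R_{S_i\cup S}(y)\in\mathcal{T}$ for some $y\in R\setminus S$. Then
  $R_{S_i}(y)\in\mathcal{T}$, so $R_{S_i}(y)=R$ by minimality, and
  $y\in K$. Hence $R_S(x)$ contains $R_{S_i\cup S}(y)$ and belongs to
  $\mathcal{T}$. By Lemma~\ref{lem:escape} again, $R_S(x)$ contains a
  set $R_{S_j}(r')\in\mathcal{T}$. The robber may move to any vertex
  of this set in round $j$, so he can repeat the argument.
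  \hfill\strut\qed
\end{pf}

\section{Conclusion}
\label{sec:conclusion}

We have shown that recontamination saves at most a constant factor in
the DAG-width game. Our results compare with earlier work as follows.
\begin{itemize}
\item In~\cite{KaKrRaSi14,AmKaKrRaSi15}, weakly monotone strategies
  are made monotone at a quadratic cost. Theorem~\ref{th:main} applies
  to all strategies, and its cost is linear. By~\cite{KrOr08}, the
  best constant lies between $4/3$ and $40$. We have not tried to
  optimise it.

\item In~\cite{LyMaTh09}, pushing gives an exact duality. Here it
  gives an approximate one: if $k$ is the least positive integer such
  that $G$ has no out-tangle of order $k$, then
  $k\leq\dagw(G)\leq40k$. Some loss is unavoidable, since an
  out-tangle also defeats cops who are not monotone.

\item Theorem~\ref{th:kelly} replaces the quadratic bound on DAG-width
  in terms of Kelly-width by the linear one conjectured
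  in~\cite{HuKr08}. It does not address the converse inequality, nor
  the cost of monotonicity in the inert game.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AmMaNiTh09} O.~Amini, F.~Mazoit, N.~Nisse, S.~Thomass\'e,
  Submodular partition functions, Discrete Math. 309 (2009)
  6000--6008.

\bibitem{AmKaKrRaSi15} S.~Akhoondian Amiri, {\L}.~Kaiser, S.~Kreutzer,
  R.~Rabinovich, S.~Siebertz, Graph searching games and width measures
  for directed graphs, in: STACS 2015, pp. 34--47.

\bibitem{Ba06} J.~Bar\'at, Directed path-width and monotonicity in
  digraph searching, Graphs Combin. 22 (2006) 161--172.

\bibitem{BeDaHuKrOb12} D.~Berwanger, A.~Dawar, P.~Hunter, S.~Kreutzer,
  J.~Obdr\v{z}\'alek, The DAG-width of directed graphs, J. Combin.
  Theory Ser. B 102 (2012) 900--923.

\bibitem{Er17} J.~Erde, Directed path-decompositions,
  arXiv:1711.00718.

\bibitem{HuKr08} P.~Hunter, S.~Kreutzer, Digraph measures: Kelly
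  decompositions, games, and orderings, Theoret. Comput. Sci. 399
  (2008) 206--219.

\bibitem{JoRoSeTh01} T.~Johnson, N.~Robertson, P.~D. Seymour,
  R.~Thomas, Directed tree-width, J. Combin. Theory Ser. B 82 (2001)
  138--154.

\bibitem{KaKrRaSi14} {\L}.~Kaiser, S.~Kreutzer, R.~Rabinovich,
  S.~Siebertz, Directed width measures and monotonicity of directed
  graph searching, arXiv:1408.4745.

\bibitem{KrOr08} S.~Kreutzer, S.~Ordyniak, Digraph decompositions and
  monotonicity in digraph searching, in: WG 2008, Lecture Notes in
  Comput. Sci. 5344, pp. 336--347; arXiv:0802.2228.

\bibitem{LyMaTh09} L.~Lyaudet, F.~Mazoit, S.~Thomass\'e, Partitions
  versus sets: a case of duality, arXiv:0903.2100.

\bibitem{Ma06} D.~Marx, Parameterized graph separation problems,
  Theoret. Comput. Sci. 351 (2006) 394--406.

\bibitem{RoSe91} N.~Robertson, P.~D. Seymour, Graph minors. X.
  Obstructions to tree-decomposition, J. Combin. Theory Ser. B 52
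  (1991) 153--190.

\bibitem{SeTh93} P.~D. Seymour, R.~Thomas, Graph searching and a
  min-max theorem for tree-width, J. Combin. Theory Ser. B 58 (1993)
  22--33.

\end{thebibliography}

\end{document}
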